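\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\qedsymbol}{$\rhd$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfB}{\mathsf{B}}
\newcommand{\sfG}{\mathsf{G}}
\newcommand{\sfQ}{\mathsf{Q}}
\newcommand{\sfPi}{\mathsf{\Pi}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\Brac}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

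\begin{center}
{\LARGE\sffamily Paracontrolled brackets and explosion\\[2mm] for systems of singular stochastic PDEs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
\begin{minipage}{0.85\textwidth}
\small\textbf{\textsf{Abstract.}} We answer in the negative the global existence question for subcritical systems $(\partial_t-\Delta)u=\sigma(u)\xi$ with smooth bounded coefficients on a torus. We use the linear parametrisation of admissible models by paracontrolled brackets. Any model can be turned into one for which a fixed system explodes, by an arbitrarily small change of a single bracket of regularity below $-1$. For a class of Gaussian noises of regularity below $-3/2$ no change is needed: the BPHZ solution of an explicit system explodes with probability arbitrarily close to one. In contrast, all systems driven by a spatial white noise on the two-dimensional torus have global solutions.
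\end{minipage}
\end{center}

\section{Introduction}

A differential equation driven by a rough path cannot explode if its vector fields are bounded together with their derivatives. The simplest singular stochastic PDE for which one can ask whether the same is true is the generalised parabolic Anderson model
\begin{equation}\label{Eq}
(\partial_t-\Delta)u=\sigma(u)\,\xi
\end{equation}
on the torus $\T^d$. Here $\sigma:\R^m\to\R^m$ is smooth and bounded with all its derivatives, and $\xi$ is a scalar distribution of parabolic H\"older regularity $\alpha\in(-2,0)$. For $\alpha>-1$ the product is classical. The bound $\|\sigma(u)\|_{\mcC^\eta}\lesssim1+\|u\|_{\mcC^\eta}$, with $-\alpha<\eta<1$, then gives an existence time that does not depend on the initial condition, so solutions are global. For $\alpha<-1$ the noise has to be lifted to a model, and regularity structures \cite{Hai,BHZ,CH} or paracontrolled calculus \cite{GIP} provide solutions that are only local in time. The obstacle to iterating the local theory is a resonance. Where $u$ has slope $p$ the function $\sigma(u)$ oscillates at frequency $p$, and a distribution of regularity $-\beta$ that oscillates in phase with it produces a mean forcing of order $p^\beta$. This is superlinear when $\beta>1$.

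For scalar equations this obstacle has been overcome. Chandra, Feltes and Weber \cite{CFW} obtained pathwise a priori bounds for $\alpha$ slightly below $-1$, and Shen, Zhu and Zhu \cite{SZZ} gave a paracontrolled approach; both works rely on the maximum principle. Sauer and Steele \cite{SS} recently proved pathwise global existence for the scalar generalised KPZ equation in the full subcritical regime. We know of no result for general systems of the form \eqref{Eq}, in either direction, in the singular regime. This is the problem treated here.

Our starting point is the theorem of Bailleul and Hoshino \cite{BH1,BH2} that the nonlinear space of admissible models has linear coordinates. A model $\sfM$ is equivalent to a family of \emph{brackets} $\Brac{\tau}\in\mcC^{|\tau|}$, indexed by trees of negative homogeneity, and these brackets are subject to no constraint. Each of them is thus a control that can be tuned to the resonance. Denote by $\sfM^\delta$ the model obtained from $\sfM$ by adding $\delta$ to the bracket of a given tree $\tau$ and keeping the other brackets. We say that a solution \emph{explodes at time $T$} if it exists on $[0,T)$ and $\|u(t)\|_\infty\to\infty$ as $t\uparrow T$. The remaining terms are defined in Section \ref{SecSetting}.

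\begin{thm}\label{ThmPath}
Let $\tau$ be a noise tree with $n$ noises, no polynomial decoration, and $|\tau|<-1$. There is a smooth periodic map $\sigma:\R^{n+3}\to\R^{n+3}$ with the following property. For every admissible model $\sfM$ and every $\eps>0$, there exist $\delta\in\mcC^{|\tau|}$ of norm at most $\eps$ and a smooth initial condition such that the solution of \eqref{Eq} associated with $\sfM^\delta$ explodes at a time $T\le\eps$.
\end{thm}

The choices $\tau=\Xi$ and $\tau=\Xi I(\Xi)$ give the next statement.

\begin{cor}\label{Cor}
For every $\alpha\in(-2,-1)$ there is a system of four equations for which the models that admit an exploding solution are dense. For $\alpha\in(-2,-3/2)$ there is a system of five equations for which they are dense among the lifts of any given noise.
\end{cor}

So the pathwise bounds of the scalar theory fail for systems throughout the singular regime. The second statement applies to space-time white noise on $\R\times\T$, although the It\^o solution of the same system is global.

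One may object that these models are chosen by an adversary. A Gaussian noise cannot be tuned to the solution, but it resonates with itself, at the order of the second bracket. This bracket has regularity below $-1$ when the noise has regularity below $-3/2$, and we show that this is enough. Write $\|(t,x)\|=|t|^{1/2}+|x|$.

\medskip

\noindent\textbf{\textsf{Assumption (A) --}} \emph{The noise $\xi$ is a centred stationary Gaussian distribution on $\R\times\T^d$ with covariance function $R$. For some $\theta\in(3/2,2)$, one of the following holds.
\begin{enumerate}
\item One has $d\ge2$, and $R(z)\asymp\|z\|^{-2\theta}$ on bounded time intervals.
\item One has $d\ge4$, the noise does not depend on time, and $R(x)\asymp|x|^{-2\theta}$.
\end{enumerate}
Moreover the BPHZ lifts of $\xi_\eps=\rho_\eps*\xi$ converge in probability, for some $\alpha\in(-2,-\theta)$ and some mollifier $\rho\ge0$.}

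\medskip

An example is $\xi=(\partial_t-\Delta+1)^{-\kappa}W$, where $W$ is a white noise on $\R\times\T^2$ and $0<\kappa<1/4$. With $P$ the heat kernel, its covariance is a multiple of
$$
\int_0^\infty\big(s(s+|t|)\big)^{\kappa-1}e^{-2s-|t|}\,P(2s+|t|,x)\,ds,
$$
so $\theta=2-2\kappa$. Its BPHZ lifts converge by \cite{CH}; see also \cite{HS}.

\begin{thm}\label{ThmGauss}
There is a smooth periodic map $\sigma:\R^{10}\to\R^{10}$ with the following property. For every noise satisfying assumption \textbf{\textsf{(A)}} and every $\eps>0$, there exist a deterministic smooth initial condition and a time $T\le\eps$ such that the BPHZ solution of \eqref{Eq} explodes at time $T$ with probability at least $1-\eps$.
\end{thm}

Spatial white noise on $\T^2$ sits at the threshold $\alpha=-1$. By Corollary \ref{Cor}, the norm of its model in any structure with $\alpha<-1$ cannot control the solution. Its first bracket, however, misses $\mcC^{-1}$ only by the square root of a logarithm, and this turns out to be just enough.

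\begin{thm}\label{ThmGlobal}
Let $\xi$ be a spatial white noise on $\T^2$. Almost surely, for every $m$, every $\sigma\in C_b^\infty(\R^m,\R^m)$ and every H\"older continuous initial condition, the BPHZ solution of \eqref{Eq} is global.
\end{thm}

We add some comments on these statements.

\begin{itemize}
\item The proof of Theorem \ref{ThmGauss} only involves trees with at most two noises. Its conclusion is unchanged if one adds constants to the counterterms of the trees with two noises, or replaces the brackets of the larger trees by arbitrary ones. No finite renormalisation of the products prevents the explosion.
\item The maps $\sigma$ in Theorems \ref{ThmPath} and \ref{ThmGauss} are periodic, so they are vector fields on a compact flat manifold.
\item We leave open the almost sure behaviour of systems driven by Gaussian noises with $1<\theta\le3/2$. Our proof of Theorem \ref{ThmGlobal} uses the fact that there is a single noise.
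\item The freedom in the choice of a lift goes back to Lyons and Victoir \cite{LV}. Explosion caused by a pure area is known for rough differential equations with unbounded vector fields \cite{Lej}. The design of a system as a sequence of stages, each triggering the next, is inspired by Tao's work \cite{Tao}. The proof of Theorem \ref{ThmGlobal} combines the Doss--Sussmann transformation \cite{Doss,Sus}, used here as a nonlinear version of the change of unknown of \cite{HL}, with a frequency cutoff adapted to the solution, a device also used in \cite{SZZ}.
\end{itemize}

Section \ref{SecSetting} fixes the setting and recalls the parametrisation by brackets. Section \ref{SecPath} describes the mechanism of explosion and proves Theorem \ref{ThmPath}. Theorems \ref{ThmGauss} and \ref{ThmGlobal} are proved in Sections \ref{SecGauss} and \ref{SecGlobal}. Appendix \ref{AppParam} recalls why the parametrisation holds in our setting, and Appendix \ref{AppTech} contains three technical estimates.

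\medskip

\noindent\textbf{\textsf{Notations}} $\bullet$ \emph{We set $\T=\R/2\pi\mathbb{Z}$ and $\mcL=\partial_t-\Delta$. The heat kernel $P$ of $\T^d$ is extended by $0$ to negative times.}

$\bullet$ \emph{For a function $f$ on $\T^d$, we write $\widehat f=\int e^{-ix_1}f(x)\,dx$. This is a single Fourier coefficient.}

$\bullet$ \emph{Constants $c,C$ may change from line to line. They never depend on the indices $j,J,N$ or on the mollification parameter.}

\section{Functional setting}\label{SecSetting}

For $-2<a<0$, the space $\mcC^a$ consists of the distributions $\zeta$ with $|\langle\zeta,\varphi_z^r\rangle|\lesssim r^a$. Here $r\le1$, the point $z$ ranges over a bounded time interval, and $\varphi_z^r$ is the parabolic rescaling at $z$ of a function $\varphi$ supported in the unit ball with $\|\varphi\|_{C^2}\le1$.

We use the regularity structure of \cite{Hai,BHZ} for equation \eqref{Eq}, with $|\Xi|=\alpha$ and $|I(\tau)|=|\tau|+2$. As usual, $\alpha$ is such that no tree containing a noise has integer homogeneity. \emph{Noise trees} are defined recursively as the products $X^k\Xi\prod_iI(\tau_i)$, where the $\tau_i$ are noise trees. The other basis vectors are the products $X^k\prod_iI(\tau_i)$, which have nonnegative homogeneity. Models are periodic in space and admissible: they realise $X$ as the multiplication by the coordinates, and $I$ through a compactly supported kernel $K$ equal to the heat kernel near the origin. The noise of a model is $\xi=\sfPi\Xi$.

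Denote by $\mcR$ the reconstruction operator, by $\mcP$ the lift of the convolution with $P$, and by $\bs f$ the Taylor lift of a smooth function $f$. We use the following facts from \cite[Sections 3--7]{Hai}.
\begin{enumerate}
\item[\textsf{(a)}] For $u_0\in\mcC^\eta$, with $\eta>0$ small, the equation $U=\mcP\big(\mathbf 1_{t>0}\,\sigma(U)\Xi\big)+Pu_0$ has a unique maximal solution among modelled distributions of order $2$. We call $u=\mcR U$ the solution of \eqref{Eq}. If its lifetime is finite, then $\|u(t)\|_{\mcC^\eta}$ is unbounded. Before that time, $U$ depends continuously on the model.
\item[\textsf{(b)}] One has $\mcR\mcP F=P*\mcR F$, and the non-polynomial part of $\mcP F$ is $IF$. On an open set where $F$ vanishes, $\mcP F$ is the Taylor lift of a solution of the heat equation.
\item[\textsf{(c)}] One has $\mcR(\bs fF)=f\,\mcR F$ for smooth $f$. Products, compositions with smooth functions, $\mcP$ and $\mcR$ are locally Lipschitz in the modelled distributions and in the model.
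\end{enumerate}

The parametrisation uses the non-canonical basis of \cite[Section 4.3]{BH2}. Set
$$
{}_\ell I(\tau)=\sum_{k\le\ell}\binom{\ell}{k}X^k\,I\big((-X)^{\ell-k}\tau\big),
$$
and let $\mcB_\bullet$ be the set of the elements $\Xi\prod_i{}_{\ell_i}I(\mu_i)$, with $\mu_i\in\mcB_\bullet$. The products $X^k\mu$, with $\mu\in\mcB_\bullet$, form a basis of the span of the noise trees. A noise tree with no polynomial decoration belongs to $\mcB_\bullet$.

\begin{prop}[Bailleul--Hoshino \cite{BH1,BH2}]\label{PropParam}
There is a homeomorphism $\sfM\mapsto(\Brac{\mu})_\mu$ from the space of admissible models onto $\prod_{\mu\in\mcB_\bullet,\,|\mu|<0}\mcC^{|\mu|}$, which is triangular in the following sense. For every $n$, the brackets with fewer than $n$ noises determine the model on the trees with fewer than $n$ noises. For $\mu\in\mcB_\bullet$ with $n$ noises, they also determine $\sfPi_z\mu-\Brac{\mu}$ if $|\mu|<0$, and $\sfPi_z\mu$ if $|\mu|>0$.
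\end{prop}

Let $\tau$ be a noise tree with $n$ noises, no polynomial decoration, and $|\tau|<0$. Denote by $\tau^{\mathfrak n}$ the same tree with a factor $X^{\mathfrak n(v)}$ at each node $v$, and set $\overline{\mathfrak n}=\sum_v\mathfrak n(v)$.

\begin{lem}\label{LemShift}
The models $\sfM$ and $\sfM^\delta$ agree on the trees with fewer than $n$ noises, and
$$
\sfPi^\delta_z\tau^{\mathfrak n}=\sfPi_z\tau^{\mathfrak n}+(\cdot-z)^{\overline{\mathfrak n}}\,\delta.
$$
\end{lem}

\begin{proof}
Inverting the definition of ${}_\ell I$ shows that $I(X^\ell\mu)-X^\ell I(\mu)$ is a combination of terms $X^k\,{}_{\ell'}I(\mu)$ with $\ell'\ne0$. Hence $\tau^{\mathfrak n}-X^{\overline{\mathfrak n}}\tau$ is a combination of terms $X^k\mu$, where $\mu\in\mcB_\bullet\setminus\{\tau\}$ has $n$ noises. By Proposition \ref{PropParam} the two models agree on these $\mu$, and $\sfPi^\delta_z\tau-\sfPi_z\tau=\delta$.
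\end{proof}

\section{From brackets to explosion}\label{SecPath}

We build systems in which two components take turns. In each of a sequence of shrinking time windows, one of them solves the heat equation, and its large slope is used to drive the other to a much larger slope. The construction is common to Theorems \ref{ThmPath} and \ref{ThmGauss}.

\subsection{A relay}\label{SubRelay}

Fix $\vartheta\in C_c^\infty\big((\frac12,\frac{15}{16})\big)$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $[\frac58,\frac78]$. Given an integer $J\ge2$, set $T=2^{-J}$ and, for $j\ge J$,
$$
t_j=T-2^{-j},\qquad W_j=(t_j,t_{j+1})\times\T^d,\qquad a_j(t)=e^{-j^2}\vartheta\big(2^j(T-t)\big).
$$
Note that $t_J=0$. The function $a=\sum_{j\ge J}a_j$ is smooth, and all its $C^k$ norms tend to $0$ as $J\to\infty$.

Our systems are autonomous, but they can read the variables $t$ and $x_1$ from a complex component $w$ with
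$$
\mcL w=0,\qquad w(0,x)=e^{T+ix_1}.
$$
Indeed $w=e^{T-t+ix_1}$, so $T-t=\log|w|$ and $e^{ix_1}=w/|w|$. Consider the sums of the $a_j$ over even $j$ and over odd $j$, and the products of these sums with $e^{ix_1}$. For $0\le t<T$, they are the values at $w(t,x)$ of smooth functions on $\C$ that do not depend on $J$ and are supported in $\{1\le|w|\le e\}$. We extend these functions $2\pi$-periodically. A system whose coefficients are built from them, and from smooth periodic functions of the other unknowns, is therefore of the form \eqref{Eq}, with $\sigma$ smooth, periodic and independent of $J$.

The unknown is $u=(w,A_0,A_1,B)$, and $A_j$ stands for $A_{j\bmod2}$. In $W_j$ we shall always have
\begin{equation}\label{EqRelay}
\mcL A_j=0,\qquad \mcL A_{j+1}=F_j.
\end{equation}
The forcing $F_j$ will carry a factor $a_j$ and depend only on $w$, $A_j$ and $B$. The forcing of each component of $B$ will depend only on $w$, $A_j$ and the preceding components of $B$. In each window the system is then solved by successive substitutions. So for any model the solution exists on $[0,T)$, and by fact \textsf{(b)} the components $w$ and $A_j$ are Taylor lifts of smooth functions in $W_j$.

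We measure the slope of $A_j$ and the gain in $W_j$ by
$$
\lambda_j=\big|\widehat{A_j(t_j)}\big|,\qquad G_j=\big\langle F_j,\psi_j\,e^{-ix_1}\big\rangle,\qquad\text{where }\psi_j(t)=e^{-(t_{j+1}-t)}.
$$

\begin{lem}\label{LemGrowth}
Given $\beta>1$ and $C\ge1$, there is $C'$ with the following property, for all $J$. If $A_J(0)=e^{C'J^2}\cos x_1$, $A_{J+1}(0)=0$, and
\begin{equation}\label{EqGain}
|G_j|\ge e^{-Cj^2}\lambda_j^\beta-e^{Cj^2}\qquad\text{for all }j\ge J,
\end{equation}
then $u$ explodes at time $T$.
\end{lem}

\begin{proof}
Set $\lambda_{J-1}=0$. The component $A_{j+1}=A_{j-1}$ solves the heat equation in $W_{j-1}$, so $|\widehat{A_{j+1}(t_j)}|\le\lambda_{j-1}$. Duhamel's formula then gives $\lambda_{j+1}\ge|G_j|-\lambda_{j-1}$.

Let $b=(1+\beta)/2$, and choose $C'$ such that $(\beta-b)\,b^kC'J^2\ge2C(J+k)^2+2$ for all $J\ge1$ and $k\ge0$. Assume that $\lambda_j\ge\exp(b^{j-J}C'J^2)$ and $\lambda_j\ge\lambda_{j-1}$, as is the case for $j=J$. Then $\lambda_j^{\beta-b}\ge3e^{2Cj^2}$, so
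$$
\lambda_{j+1}\ge3e^{Cj^2}\lambda_j^b-e^{Cj^2}-\lambda_j\ge\lambda_j^b.
$$
The assumption thus holds at rank $j+1$, and $\lambda_j\to\infty$. It remains to note that $|\widehat{A_j(t)}|\ge\lambda_j/e$ on $[t_j,t_{j+1}]$.
\end{proof}

From now on $\chi$ is a smooth $2\pi$-periodic function equal to the identity on $[-1,1]$. The initial condition is the one of Lemma \ref{LemGrowth}, with $B(0)=0$.

\subsection{Tuning one bracket}

We prove Theorem \ref{ThmPath}. Set $\beta=-|\tau|\in(1,2)$. The components $A_0,A_1$ are real, and there is one real component $B_v$ for each node $v$ of $\tau$ other than the root $\varrho$. With $w$, this makes $n+3$ real unknowns. Write $v'\succ v$ if $v'$ is a child of $v$. The system is \eqref{EqRelay} with
$$
\mcL B_v=a\prod_{v'\succ v}\chi(B_{v'})\,\xi,\qquad F_j=a_j\cos(A_j)\prod_{v\succ\varrho}\chi(B_v)\,\xi.
$$

\medskip

\textbf{\textsf{$\bullet$ The components $B_v$.}} Define modelled distributions, starting from the leaves, by $\bs B_v=\mcP\big(\bs a\,\Xi\prod_{v'\succ v}\bs B_{v'}\big)$. They only involve trees with fewer than $n$ noises, so they are the same for all the models $\sfM^\delta$. By fact \textsf{(c)} they tend to $0$ as $J\to\infty$. We fix $J$ so large that $2^{1-J}\le\eps$ and $|\mcR\bs B_v|<1$ for all $v$. Then $\chi(\bs B_v)=\bs B_v$, so the $\bs B_v$ solve their equations.

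\medskip

\textbf{\textsf{$\bullet$ The effect of $\delta$.}} The forcing $F_j$ is the reconstruction of
$$
\bs F_j=\bs{\phi}_\varrho\,\Xi\prod_{v\succ\varrho}\bs B_v,\qquad\text{where }\phi_\varrho=a_j\cos A_j.
$$
Given the smooth function $A_j$, this is a modelled distribution of order $\alpha+2>0$ for both $\sfM$ and $\sfM^\delta$. It involves trees with at most $n$ noises. Set $\phi_v=a$ for $v\ne\varrho$. By fact \textsf{(b)}, the part of $\bs F_j(z)$ with exactly $n$ noises is
$$
\sum_{|\tau^{\mathfrak n}|<\alpha+2}\ \prod_v\frac{\partial^{\mathfrak n(v)}\phi_v(z)}{\mathfrak n(v)!}\ \tau^{\mathfrak n}.
$$
By Lemma \ref{LemShift} and the Leibniz rule, $(\sfPi_z^\delta-\sfPi_z)\bs F_j(z)$ is the product of $\delta$ with the Taylor polynomial of $\prod_v\phi_v$ at $z$, made of the terms of degree less than $\alpha+2+\beta$. The uniqueness of the reconstruction gives
$$
\mcR^{\sfM^\delta}\bs F_j=\mcR^{\sfM}\bs F_j+a_j^n\cos(A_j)\,\delta.
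$$
Therefore
\begin{equation}\label{EqAffine}
G_j=G_j^0+\langle\delta,\Theta_j\rangle,\qquad\Theta_j=\psi_j\,a_j^n\,e^{-ix_1}\cos A_j,
\end{equation}
where $G_j^0$ depends only on $\sfM$ and on the restriction of $A_j$ to $W_j$. By induction, this restriction depends on $\delta$ only through its restriction to the earlier windows.

\medskip

\textbf{\textsf{$\bullet$ The choice of $\delta$.}} We take $\delta=\sum_{j\ge J}\delta_j$ with $\delta_j\in C_c^\infty(W_j)$, and choose the $\delta_j$ one after the other. When $\delta_j$ has to be chosen, $G_j^0$ and $\Theta_j$ are already known.

A smooth real function $h$ on $\T$ satisfies $\int|(\cos h)'|\ge2\lfloor\osc h/\pi\rfloor$ and $|\int e^{-ix_1}h|\le2\pi\osc h$. Apply this to $A_j$ along each line in the direction $x_1$, at the times where $a_j=e^{-j^2}$. Since $|\widehat{A_j(t)}|\ge\lambda_j/e$, we get
$$
\|\partial_1\Theta_j\|_{L^1}\ge c\,2^{-j}e^{-nj^2}(\lambda_j-C).
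$$
Lemma \ref{LemDual} provides a real $\delta_j\in C_c^\infty(W_j)$ with
$$
\|\delta_j\|_{\mcC^{-\beta}}\le2^{-j},\qquad|\langle\delta_j,\Theta_j\rangle|\ge c\,2^{-j}\|\partial_1\Theta_j\|_{L^1}^\beta.
$$
Replacing $\delta_j$ by $-\delta_j$ if necessary, we obtain from \eqref{EqAffine} that $|G_j|\ge|\langle\delta_j,\Theta_j\rangle|$. This gives \eqref{EqGain}, with a constant that depends only on $\tau$ and $d$. Finally $\|\delta\|_{\mcC^{-\beta}}\le2^{1-J}\le\eps$, and Lemma \ref{LemGrowth} concludes the proof of Theorem \ref{ThmPath}.\hfill$\rhd$

\section{From Gaussian noises to explosion}\label{SecGauss}

We prove Theorem \ref{ThmGauss}. The bracket of $\Xi I(\Xi)$ can no longer be chosen. We therefore place the oscillating factor at both nodes of this tree, so that the resonance appears in the expectation. We compute this expectation for frozen data, and then show that the fluctuations are small uniformly in the data. Throughout this section $\beta=2\theta-2\in(1,2)$.

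\subsection{The system}

The components $A_0,A_1$ are now complex and $B$ takes its values in $\R^4$. With $w$, this makes ten real unknowns. For $A\in\C$ set
$$
\omega(A)=\big(\cos\operatorname{Re}A,\ \sin\operatorname{Re}A,\ \cos\operatorname{Im}A,\ \sin\operatorname{Im}A\big),
$$
so that $|\omega|^2=2$. In $W_j$ the system is \eqref{EqRelay} with
$$
\mcL B=a_j\,\omega(A_j)\,\xi,\qquad F_j=a_j\,e^{ix_1}\,\big(\chi(B)\cdot\omega(A_j)\big)\,\xi,
$$
where $\chi$ acts on each coordinate.

For a smooth function $f$ supported in $[0,1]\times\T^d$, define the distribution
$$
\sfQ[f]=\mcR\big(\Xi\,\mcP(\bs f\Xi)\big).
$$
By fact \textsf{(c)}, there exist an integer $k$ and an almost surely finite random variable $\Lambda$ such that
\begin{equation}\label{EqPathwise}
\|f\xi\|_{\mcC^\alpha}+\|\sfQ[f]\|_{\mcC^\alpha}\le\Lambda\|f\|_{C^k}\qquad\text{for all }f.
\end{equation}
For a smooth model, $\mcR F(z)=(\sfPi_zF(z))(z)$. The only trees with two noises that carry a BPHZ counterterm are $\Xi I(\Xi)$ and possibly the $\Xi I(X_i\Xi)$, where $X_i$ is a space variable. Hence $\sfQ[f]$ is the limit in probability of
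\begin{equation}\label{EqQ}
\xi_\eps\,P*(f\xi_\eps)-c_\eps f-\sum_{i=1}^dc_\eps^i\,\partial_if,\qquad\text{with }c_\eps=\int KR_\eps.
\end{equation}
Here the $c_\eps^i$ are constants and $R_\eps\ge0$ is the covariance of $\xi_\eps$.

Let $v=(v_A,v_B):\T^d\to\C\times\R^4$ be continuous, and let $(A,B^\circ)$ be the solution of the heat equation equal to $v$ at time $t_j$. Set $f=a_j\,\omega(A)$ and
\begin{align*}
\sfB_j(v)&=P*(f\xi),\\
\mathsf F_j(v)&=\sum_{l=1}^4f_l\,\sfQ[f_l]+(f\cdot B^\circ)\,\xi,\qquad\sfG_j(v)=\langle\mathsf F_j(v),\psi_j\rangle.
\end{align*}
For the actual data $v=(A_j(t_j),B(t_j))$, one has $B=B^\circ+\sfB_j(v)$ in $W_j$. If the coordinates of $B$ stay in $(-1,1)$, then $\chi$ acts on them as the identity, and facts \textsf{(b)} and \textsf{(c)} give
\begin{equation}\label{EqIdent}
F_j=e^{ix_1}\mathsf F_j(v),\qquad G_j=\sfG_j(v).
\end{equation}

\subsection{Frozen data}

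Let $P_1=P\,\mathbf 1_{0<t<1}$ and $\widetilde P_1(z)=P_1(-z)$. On bounded time intervals, and uniformly in $\eps$,
\begin{equation}\label{EqConv}
\|R_\eps\|_{L^1}+\|P_1*P_1*R_\eps\|_\infty+\|P_1*\widetilde P_1*R_\eps\|_\infty\le C.
\end{equation}
It suffices to check this for $R$. In the first case of assumption \textbf{\textsf{(A)}} one has $2\theta<4\le d+2$ and $P_1(z)\lesssim\|z\|^{-d}$. One convolution thus turns $\|z\|^{-2\theta}$ into $\|z\|^{2-2\theta}$, and a second one gives a bounded function. In the second case one argues in the same way in the space variable, using $2\theta<4\le d$ and $\int P_1\,dt\lesssim|x|^{2-d}$.

\begin{lem}\label{LemFrozen}
Let $v$ be deterministic, with $\|v_B\|_\infty\le1$, and let $j$ be large enough.
\begin{enumerate}
\item[\textsf{(i)}] For $z\in W_j$, the variable $\sfB_j(v)(z)$ is centred Gaussian, with variance at most $Ce^{-2j^2}$.
\item[\textsf{(ii)}] The variable $\sfG_j(v)$ lies in the sum of the Wiener chaoses of order at most $2$, and its variance is at most $Ce^{-2j^2}$.
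\item[\textsf{(iii)}] One has $\E\,\sfG_j(v)\le-e^{-3j^2}|\widehat{v_A}|^\beta+C$.
\end{enumerate}
\end{lem}

\begin{proof}
In a finite sum of chaoses, convergence in probability implies convergence in $L^2$ \cite[Chapter 6]{Jan}. We may thus work with \eqref{EqQ} and let $\eps\to0$.

\smallskip

$\bullet$ Since $|f_l|\le e^{-j^2}$, item \textsf{(i)} follows from the bound on $P_1*\widetilde P_1*R_\eps$. The part of $\sfG_j(v)$ in the first chaos has variance at most $Ce^{-2j^2}\|R_\eps\|_{L^1}$. Symmetrising a kernel does not increase its norm, so the part in the second chaos has variance at most
$$
Ce^{-4j^2}\iint_{W_j\times W_j}R_\eps(z-y)\,\big(P_1*\widetilde P_1*R_\eps\big)(z-y)\,dz\,dy\le Ce^{-4j^2}.
$$
This proves \textsf{(ii)}. Note that these bounds do not depend on $v_A$.

\smallskip

$\bullet$ We turn to the expectation. The counterterms $c_\eps^i$ do not contribute, because $\sum_lf_l\,\partial_if_l=\partial_i(a_j^2)=0$. For $z=(t,x)$ and $z'=(t',x')$ one has
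$$
f(z)\cdot f(z')=a_j(t)a_j(t')\Big(2-\tfrac12\big|\omega(A(z))-\omega(A(z'))\big|^2\Big).
$$
The expectation at level $\eps$ is therefore $S_\eps-D_\eps$, where
\begin{align*}
S_\eps&=2\int\psi_j(t)a_j(t)\Big(\int(P_1R_\eps)(z-z')\,a_j(t')\,dz'-c_\eps a_j(t)\Big)dz,\\
D_\eps&=\frac12\iint\psi_j(t)a_j(t)a_j(t')\,(P_1R_\eps)(z-z')\,\big|\omega(A(z))-\omega(A(z'))\big|^2\,dz\,dz'.
\end{align*}
The difference $\int P_1R_\eps-c_\eps$ is bounded. Moreover $|a_j(t')-a_j(t)|\le C|t-t'|$ and $tP_1\le P_1*P_1$. So \eqref{EqConv} gives $|S_\eps|\le C$. By Fatou's lemma $\E\,\sfG_j(v)\le C-D$, where $D$ is defined like $D_\eps$ with $R$ in place of $R_\eps$.

\smallskip

$\bullet$ It remains to bound $D$ from below. Restrict the integral to $2^j(T-t)\in[\frac58,\frac68]$ and $r=t-t'\le2^{-j-3}$, so that $a_j(t)=a_j(t')=e^{-j^2}$. In both cases of assumption \textbf{\textsf{(A)}} one has $(PR)(r,\cdot)\ge c\,r^{-\theta}k_r$, where $k_r$ is the uniform probability density on the ball of radius $\sqrt r$. The Fourier multiplier $\mathfrak m_r(\nu)$ of $k_r$ satisfies $1-|\mathfrak m_r(\nu)|\ge c$ when $r|\nu|^2\ge1$.

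Let $h$ be the real or the imaginary part of $A$, and let $\varphi_\nu(t)$ be the Fourier coefficients of $\varphi=e^{ih(t,\cdot)}$. Parseval's identity gives
$$
\iint k_r(x-x')\,\big|e^{ih(t,x)}-e^{ih(t-r,x')}\big|^2dx\,dx'\ge c\sum_\nu\big(1-|\mathfrak m_r(\nu)|\big)\,|\varphi_\nu(t)|^2.
$$
Multiply by $r^{-\theta}$ and integrate over $r\le2^{-j-3}$. For $|\nu|^2\ge2^{j+4}$, the interval $[|\nu|^{-2},2|\nu|^{-2}]$ contributes at least $c|\nu|^\beta|\varphi_\nu(t)|^2$. Since $|\varphi|=1$, the result is at least
$$
c\sum_\nu|\nu|^\beta|\varphi_\nu(t)|^2-C2^j\ge c\,|\widehat{h(t)}|^\beta-C2^j,
$$
by Lemma \ref{LemSobolev}. Sum over the two choices of $h$ and integrate in $t$. As $|\widehat{A(t)}|\ge|\widehat{v_A}|/e$, we obtain
$$
D\ge c\,2^{-j}e^{-2j^2}\big(|\widehat{v_A}|^\beta-C2^j\big),
$$
and \textsf{(iii)} follows.
\end{proof}

\subsection{Uniformity in the data}

The actual data depend on the noise. They are, however, smoothed by the heat flow before $a_j$ is switched on, and this leaves few possibilities for them. For an integer $q\ge2$ to be chosen, set
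$$
H_j=\exp(q^j),\qquad V_j=\big\{v\,;\ \|v_A\|_\infty\le H_j,\ \|v_B\|_\infty\le1\big\},\qquad s_j=2^{-j-5}.
$$
On the support of $a_j$ one has $t-t_j\ge2s_j$. There, the $C^k$ norm of $(A,B^\circ)$ is at most $C2^{Cj}\|e^{s_j\Delta}v\|_\infty$. Combine this with \eqref{EqPathwise} and the Schauder estimate, and use $2^j\le H_j$. We find $\eta>0$ and $C_0\ge1$, \emph{independent of $q$}, such that on the event $\{\Lambda\le2^J\}$, for all $j\ge J$ and $v,v'\in V_j$,
\begin{align}
\|\sfB_j(v)\|_{\mcC^\eta}+\big\|P*\big(e^{ix_1}\mathsf F_j(v)\big)\big\|_\infty&\le H_j^{C_0},\label{EqUpper}\\
\|\sfB_j(v)-\sfB_j(v')\|_\infty+|\sfG_j(v)-\sfG_j(v')|&\le H_j^{C_0}\,\big\|e^{s_j\Delta}(v-v')\big\|_\infty,\label{EqLip}
\end{align}
with norms taken over $W_j$. We fix an integer $q\ge C_0+2$.

\begin{lem}\label{LemUniform}
There are events $\Omega_J\subset\{\Lambda\le2^J\}$, with probability tending to $1$ as $J\to\infty$, on which one has, for all $j\ge J$ and all $v\in V_j$,
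$$
\|\sfB_j(v)\|_{L^\infty(W_j)}\le3e^{-j},\qquad|\sfG_j(v)|\ge e^{-4j^2}|\widehat{v_A}|^\beta-C.
$$
\end{lem}

\begin{proof}
By Lemma \ref{LemCover}, there is a deterministic set $V_j'\subset V_j$ of cardinality at most $\exp(q_1^j)$ that is $H_j^{-C_0-1}$-dense in $V_j$ for the seminorm $\|e^{s_j\Delta}\cdot\|_\infty$. Let $W_j'$ be an $H_j^{-(C_0+1)/\eta}$-dense subset of $W_j$ of cardinality at most $H_j^C$. Define $\Omega_J$ as the event on which $\Lambda\le2^J$ and
$$
|\sfB_j(v')(z')|\le e^{-j},\qquad|\sfG_j(v')-\E\,\sfG_j(v')|\le1,
$$
for all $j\ge J$, $v'\in V_j'$ and $z'\in W_j'$.

By Lemma \ref{LemFrozen} and the exponential tail bound in the second chaos \cite[Chapter 6]{Jan}, each of these inequalities fails with probability at most $C\exp(-ce^{j^2})$. At rank $j$ there are at most $\exp(q_1^j+Cq^j)$ of them. The product of these two bounds is summable in $j$, so $\mathbb P(\Omega_J)\to1$.

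On $\Omega_J$, the bound on $\sfB_j(v)$ follows from \eqref{EqUpper} and \eqref{EqLip}, since $H_j^{-1}\le e^{-j}$. Let $v'\in V_j'$ be a point closest to $v$. Then $\sfG_j(v)\le\E\,\sfG_j(v')+2$ by \eqref{EqLip}, and $|\widehat{v'_A}|\ge|\widehat{v_A}|-1$ for $J$ large. Item \textsf{(iii)} of Lemma \ref{LemFrozen} gives the second bound.
\end{proof}

We can now conclude. Let $C'$ be given by Lemma \ref{LemGrowth} for the lower bound of Lemma \ref{LemUniform}. Take $J$ so large that $2^{-J}\le\eps$, $\mathbb P(\Omega_J)\ge1-\eps$ and $e^{C'J^2}\le H_J$. On $\Omega_J$ we show by induction that
$$
\|A_0(t_j)\|_\infty\le H_j,\qquad\|A_1(t_j)\|_\infty\le H_j,\qquad\|B(t_j)\|_\infty\le\sum_{J\le i<j}3e^{-i}.
$$
This holds for $j=J$. If it holds at rank $j$, the actual data belong to $V_j$. The maximum principle for the heat equation and Lemma \ref{LemUniform} give $|B|\le\sum_{J\le i\le j}3e^{-i}<1$ in $W_j$, so \eqref{EqIdent} holds. By \eqref{EqUpper}, $A_0$ and $A_1$ are bounded at time $t_{j+1}$ by $H_j+H_j^{C_0}\le H_{j+1}$. This completes the induction.

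Thus \eqref{EqIdent} holds for all $j\ge J$, and Lemma \ref{LemUniform} gives \eqref{EqGain}. By Lemma \ref{LemGrowth} the solution explodes at time $T$ on $\Omega_J$, which proves Theorem \ref{ThmGauss}.\hfill$\rhd$

\section{From logarithmic bounds on the brackets to global solutions}\label{SecGlobal}

We prove Theorem \ref{ThmGlobal}. The point is that the slope of the solution needs a time of order $1/N$ to go from $2^N$ to $2^{N+2}$, and that the harmonic series diverges.

\subsection{The data and a change of unknown}

Take $\alpha\in(-9/8,-1)$. The solution associated with the BPHZ lift of $\xi_\eps$ is the global classical solution of
\begin{equation}\label{EqRen}
\mcL u=\sigma(u)\,\xi_\eps-c_\eps\,D\sigma(u)\sigma(u).
\end{equation}
Let $(\Delta_j)_{j\ge0}$ be Littlewood--Paley blocks on $\T^2$. Let $Y_\eps$ be the solution with zero mean of $-\Delta Y_\eps=\xi_\eps-\overline{\xi}$, where $\overline\xi$ is the mean of $\xi$. Along a deterministic sequence $\eps\to0$, the models converge almost surely, and there is an almost surely finite $\Lambda$ such that
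\begin{equation}\label{EqData}
\|\Delta_j\xi_\eps\|_\infty\le\Lambda\,2^j\sqrt{j+1},\qquad\big\||\nabla Y_\eps|^2-c_\eps\big\|_{\mcC^{-1/4}}\le\Lambda.
\end{equation}
Indeed, $\Delta_j\xi$ is a Gaussian field with variance $O(4^j)$, and its supremum is comparable to its maximum over $O(4^j)$ points. This gives the first bound for $\xi$, by the Borel--Cantelli lemma, and hence for $\xi_\eps$. For the second bound, denote by $\circ$ the resonant product. The bracket $\xi_\eps\circ Y_\eps-c_\eps$ converges in probability in $\mcC^{-1/4}$ by \cite[Section 5]{GIP}. It remains to use
$$
\nabla Y_\eps\circ\nabla Y_\eps=(\xi_\eps-\overline\xi)\circ Y_\eps+\tfrac12\Delta(Y_\eps\circ Y_\eps)
$$
and the usual estimates on paraproducts.

The rest of the proof is deterministic. We drop the index $\eps$, and constants may depend on $\Lambda$ and $\sigma$. For $N\ge1$ set $r=2^{-N}$, $S_N=\sum_{j\le N}\Delta_j$, and
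$$
\tn{f}_N=\|f\|_\infty+r^{1/2}[f]_{1/2},\qquad\|f\|_{N}=\|S_Nf\|_\infty+\sup_{j>N}2^{-(j-N)/4}\|\Delta_jf\|_\infty,
$$
where $[\cdot]_{1/2}$ is the H\"older seminorm. These are the $\mcC^{1/2}$ and $\mcC^{-1/4}$ norms of $f(r\,\cdot)$. So $\|fg\|_N\le C\tn{f}_N\|g\|_N$, with $C$ independent of $N$. The first norm is submultiplicative, and it does not increase under the heat flow. Treating the low and the high frequencies separately, one also has
\begin{equation}\label{EqDuhamel}
\Big|\!\Big|\!\Big|\nabla\int_0^te^{(t-s)\Delta}F(s)\,ds\Big|\!\Big|\!\Big|_N\le C(\sqrt t+r)\sup_{s\le t}\|F(s)\|_N.
\end{equation}

Set $Y^N=Y-S_NY$, so that $\xi=S_N\xi-\Delta Y^N$. From \eqref{EqData},
\begin{equation}\label{EqSizes}
\begin{aligned}
\|S_N\xi\|_\infty&\le C\sqrt N/r,&\qquad\tn{Y^N}_N&\le Cr\sqrt N,\\
\|\nabla Y^N\|_N&\le C\sqrt N,&\big\||\nabla Y^N|^2-c_\eps\big\|_N&\le Cr^{-1/4}.
\end{aligned}
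\end{equation}
For the last bound, write $|\nabla Y^N|^2=|\nabla Y|^2-2\nabla Y^N\cdot\nabla S_NY-|\nabla S_NY|^2$ and use $\tn{\nabla S_NY}_N\le CN^{3/2}$. Fix $N_0$ such that $\|Y^N\|_\infty\le1$ for $N\ge N_0$.

Let $\Phi(y,v)$ be the flow of $\sigma$ at time $y$, and define $v^N$ by $u=\Phi(Y^N,v^N)$. The chain rule turns \eqref{EqRen} into
\begin{equation}\label{EqV}
\mcL v^N=\sigma(v^N)\,S_N\xi+g_1\,\big(|\nabla Y^N|^2-c_\eps\big)+g_2\,\nabla v^N\cdot\nabla Y^N+Y^Ng_3(\nabla v^N,\nabla v^N).
\end{equation}
The $g_i$ are evaluated at $(Y^N,v^N)$, and are defined by
$$
g_1=(D_v\Phi)^{-1}D\sigma(\Phi)\sigma(\Phi),\quad g_2=2(D_v\Phi)^{-1}D\sigma(\Phi)D_v\Phi,\quad y\,g_3=(D_v\Phi)^{-1}D_v^2\Phi.
$$
The last definition makes sense because $D_v^2\Phi(0,\cdot)=0$. The $g_i$ are bounded with all their derivatives on $\{|y|\le2\}$.

\subsection{Climbing the scales}

\begin{lem}\label{LemStep}
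There exist $N_1\ge N_0$ and $c>0$ with the following property. If $N\ge N_1$ and $\tn{\nabla v^N(t_0)}_N\le2^N$, then for all $t\in[t_0,t_0+c/N]$ one has
$$
\tn{\nabla v^N(t)}_N\le2^{N+1},\qquad\tn{\nabla v^{N+2}(t)}_{N+2}\le2^{N+2}.
$$
\end{lem}

\begin{proof}
As long as $\tn{\nabla v^N}_N\le2/r$, one has $\tn{g(Y^N,v^N)}_N\le C$ for every bounded Lipschitz function $g$. By \eqref{EqSizes}, each of the four terms on the right of \eqref{EqV} then has $\|\cdot\|_N$ norm at most $C\sqrt N/r$. For the last term, this is because the factor $Y^N$ compensates for one power of $1/r$. By \eqref{EqDuhamel},
$$
r\,\tn{\nabla v^N(t)}_N\le1+C\sqrt N\big(\sqrt{t-t_0}+r\big).
$$
The right-hand side is at most $3/2$ if $t-t_0\le c/N$ and $N$ is large. The first bound follows by continuity in time.

Next, $v^{N+2}=\Phi(Z,v^N)$ with $Z=Y^N-Y^{N+2}$. One has $\tn{Z}_N\le Cr\sqrt N$ and $\tn{\nabla Z}_N\le C\sqrt N$, and
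$$
\nabla v^{N+2}=D_v\Phi(Z,v^N)\,\nabla v^N+\sigma(v^{N+2})\,\nabla Z.
$$
Since $D_v\Phi(0,\cdot)$ is the identity, we get $\tn{\nabla v^{N+2}}_N\le(1+Cr\sqrt N)\,2/r+C\sqrt N$. This is at most $4/r$ for $N$ large, and $\tn{\cdot}_{N+2}\le\tn{\cdot}_N$.
\end{proof}

To start the induction, let $t_*>0$ be smaller than the lifetime of the limit solution. The function $Y^{N_0}$ differs from $K*\xi$ by a smooth function, so it lifts to a modelled distribution $\bs Y$ whose non-polynomial part is $I(\Xi)$. The only non-polynomial tree of homogeneity below $3/2$ that can appear in $\Phi(-\bs Y,U)$ is $I(\Xi)$. Its coefficient is
$$
-\sigma(v^{N_0})+D_v\Phi(-Y^{N_0},u)\,\sigma(u)=0.
$$
By facts \textsf{(a)} and \textsf{(c)}, $v^{N_0}(t_*)$ is therefore bounded in $\mcC^{3/2}$, uniformly for small $\eps$. Now $v^N=\Phi(Y^{N_0}-Y^N,v^{N_0})$, so $\tn{\nabla v^N(t_*)}_N\le CN^{3/2}$, with a constant that also depends on the initial condition. The hypothesis of Lemma \ref{LemStep} thus holds at time $t_*$ for some $N\ge N_1$ independent of $\eps$.

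Apply the lemma at ranks $N,N+2,N+4,\dots$ The corresponding time intervals cover $[t_*,\infty)$, because $\sum_k c/(N+2k)=\infty$. On each of them, \eqref{EqV} also bounds the increase of the supremum norm. Hence the solution of \eqref{EqRen} is bounded in $\mcC^{1/2}$ on every compact subinterval of $[t_*,\infty)$, uniformly in $\eps$. By fact \textsf{(a)} the lifetime of the limit solution is infinite. This proves Theorem \ref{ThmGlobal}.\hfill$\rhd$

\appendix

\section{The parametrisation by brackets}\label{AppParam}

The results of \cite{BH1,BH2} are written for the isotropic scaling, and their authors point out that the anisotropic case is identical. We recall their argument for Proposition \ref{PropParam}. It only needs results of \cite{Hai} that hold for any scaling and preserve periodicity.

In this appendix $\Delta$ is the coproduct. The computation of \cite[Section 4.3]{BH2} shows that $\Delta({}_\ell I\mu)-({}_\ell I\otimes\mathrm{Id})\Delta\mu$ only has polynomials in its left factors. Let $\mu\in\mcB_\bullet$ have $n$ noises. By multiplicativity, each term of $\Delta\mu-\mu\otimes\mathbf 1$ has fewer than $n$ noises in its left factor. The same holds for its right factor, since the noise at the root stays on the left.

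Assume that the model is known on the trees with fewer than $n$ noises. Then $\sfPi_z\mu=\sfPi\mu-\sfPi_z\bs h_\mu(z)$, where $\bs h_\mu$ is a known modelled distribution of order $|\mu|$. The bound required of $\sfPi_z\mu$ says exactly that $\sfPi\mu$ is a reconstruction of $\bs h_\mu$.

If $|\mu|>0$, there is exactly one reconstruction \cite[Theorem 3.10]{Hai}. If $|\mu|<0$, the reconstructions form an affine space over $\mcC^{|\mu|}$, and the same theorem provides one that depends continuously on the data. The bracket $\Brac{\mu}$ is the difference between $\sfPi\mu$ and such a reference reconstruction, which is given in \cite{BH1,BH2} by paraproducts. The choice of the reference plays no role in our proofs.

The model then extends uniquely and continuously to the $X^k\mu$ by admissibility, to their images by $I$ by \cite[Theorem 5.14]{Hai}, and to the products of planted trees by pointwise multiplication. An induction on $n$ concludes.

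\section{Technical estimates}\label{AppTech}

\begin{lem}\label{LemDual}
Let $\beta\in(1,2)$, and let $W\subset(0,1)\times\T^d$ be an open time slab. For every complex $\Theta\in C_c^\infty(W)$ with $|\Theta|\le1$, there is a real $\delta\in C_c^\infty(W)$ with
$$
\|\delta\|_{\mcC^{-\beta}}\le1,\qquad|\langle\delta,\Theta\rangle|\ge c\,\|\partial_1\Theta\|_{L^1}^\beta,
$$
where $c$ depends only on $\beta$ and $d$.
\end{lem}

\begin{proof}
Set $b=\|\partial_1\Theta\|_{L^1}$, which we may assume positive. Pick a real $\zeta\in C_c^\infty(W)$ with $|\zeta|\le1$ and $|\langle\partial_1\zeta,\Theta\rangle|\ge b/4$. Let $\mathsf A_s$ be the average over the translations of length at most $s$ in the direction $x_1$. Then $|\langle\partial_1\mathsf A_s\zeta,\Theta\rangle|\le C/s$, and we choose $s=8C/b$. The function $\delta'=\partial_1(\zeta-\mathsf A_s\zeta)$ then satisfies $|\langle\delta',\Theta\rangle|\ge b/8$. On the other hand,
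$$
|\langle\delta',\varphi_z^r\rangle|\le\big\|(1-\mathsf A_s)\partial_1\varphi_z^r\big\|_{L^1}\le C\min(r^{-1},sr^{-2})\le Cs^{\beta-1}r^{-\beta}.
$$
So $\|\delta'\|_{\mcC^{-\beta}}\le Cb^{1-\beta}$, and it suffices to normalise $\delta'$.
\end{proof}

The next estimate is where the condition $\theta>3/2$ is used. It reflects the threshold $1/2$ for lifting circle-valued Sobolev maps \cite{BBM}.

\begin{lem}\label{LemSobolev}
Let $\beta\in(1,2)$ and let $h:\T^d\to\R$ be smooth. The Fourier coefficients of $\varphi=e^{ih}$ satisfy
$$
\sum_\nu|\nu|^\beta|\varphi_\nu|^2\ge c\,|\widehat h|^\beta-C.
$$
\end{lem}

\begin{proof}
First let $d=1$, and set $M=\lfloor\osc h/\pi\rfloor$. There are $M$ intervals $I_1,\dots,I_M$ with disjoint interiors, across each of which $h$ changes by $\pi$. Since $\beta>1$, the fractional Morrey inequality on $I_l$ gives
$$
4\le C\,|I_l|^{\beta-1}\iint_{I_l\times I_l}\frac{|\varphi(x)-\varphi(y)|^2}{|x-y|^{1+\beta}}\,dx\,dy.
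$$
Sum over $l$ and use convexity, together with $\sum_l|I_l|\le2\pi$. This yields
$$
\sum_\nu|\nu|^\beta|\varphi_\nu|^2\ge c\sum_l|I_l|^{1-\beta}\ge cM^\beta\ge c(\osc h)^\beta-C.
$$
For general $d$, bound $|\nu|$ from below by $|\nu_1|$ and apply this inequality on each line in the direction $x_1$. Jensen's inequality concludes, since $|\widehat h|\le2\pi\int\osc_{x_1}h\,dx_2\cdots dx_d$.
\end{proof}

\begin{lem}\label{LemCover}
Let $q\ge2$, $H_j=\exp(q^j)$, $s_j=2^{-j-5}$ and $C_1>0$. There is $q_1$ such that the following holds for $j$ large. Every set $V$ of continuous maps $\T^d\to\R^6$ bounded by $2H_j$ has a subset of cardinality at most $\exp(q_1^j)$ that is $H_j^{-C_1}$-dense in $V$ for the seminorm $\|e^{s_j\Delta}\cdot\|_\infty$.
\end{lem}

\begin{proof}
For $v\in V$, the Fourier modes with $|\nu|>(2q)^j$ contribute to $e^{s_j\Delta}v$ at most
$$
CH_j\,s_j^{-d/2}\exp\big(-2^{-6}(2q^2)^j\big),
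$$
which is less than $H_j^{-C_1}/4$ for $j$ large. There remain $O((2q)^{jd})$ coefficients, each of size $O(H_j)$. Partition their range into cubes of side $H_j^{-C_1-1}$, and pick one element of $V$ in each cell that is attained. This set has the required density for $j$ large, and the logarithm of its cardinality is $O\big((2q)^{jd}q^j\big)$.
\end{proof}

\end{document}
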